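\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\parag}[1]{\medskip\noindent{\bfseries #1}}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}

\title{Topology of the Julia set for hyperbolic H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Ingram's classification problem for the connected Julia sets of hyperbolic complex H\'enon maps, of any degree and any Jacobian. Unless they are solenoids, two such sets are homeomorphic if and only if the maps have iterates which are topologically conjugate on them. For quadratic maps with small Jacobian, the kneading sequence is a complete invariant of the homeomorphism type.
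\end{abstract}

\section{Introduction and basic theory}

Ingram's problem asks whether an inverse limit, regarded only as a topological space, remembers the map that generates it. It is motivated by the classification of H\'enon attractors. Barge, Bruin and \v Stimac \cite{BBS} solved it for tent maps, with the help of a ray lying outside the core of the inverse limit. Without the ray the problem is harder; see \cite{ABC}. For self-similar tiling spaces, whose leaves are Euclidean, there are rigidity theorems of Barge and Swanson \cite{BSw} and of Kwapisz \cite{Kw}.

In complex dynamics, Cabrera \cite{Ca} and Cabrera and Kawahira \cite{CK} recovered the combinatorics of certain quadratic polynomials from the regular parts of their inverse limits. They also work outside the chaotic set, on a cone over a solenoid in the basin of infinity.

The complex counterpart of the core is the Julia set $J_f$ of a H\'enon map $f$. For small perturbations of a hyperbolic polynomial, it is the inverse limit of the Julia set of the polynomial \cite{HO}. Bedford and Smillie \cite{BS7} showed that for every hyperbolic $f$, a connected $J_f$ is a quotient of a solenoid. Does the space $J_f$ alone determine the dynamics? As far as we know, this question was open even for small perturbations of quadratic polynomials.

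We answer it for all hyperbolic H\'enon maps with connected Julia set. If $J_f$ is not a solenoid, then every homeomorphism $J_f\to J_g$ can be moved a bounded distance along the unstable leaves to become a conjugacy between iterates of $f$ and $g$ (Main Theorem). No orientation, and no extension to $\C^2$, is assumed. Both restrictions on $J_f$ are needed: the solenoids of degrees $6$ and $12$ are homeomorphic, and so are all horseshoes.

We follow \cite{CK} in recovering dynamics from topology, and two of our ideas have analogues there. The first is to cut the space, level by level, into blocks with finitely many boundary components. The second is that branching of the leaves is visible to the topology, and rules out the translation which remains after a homeomorphism has been normalized. Here no solenoid at infinity is available to provide the normal form. We obtain it instead by conjugating with high iterates, as is done for tilings in \cite{Kw}. The new point is that a connected set with few boundary points has its diameter controlled by its measure. This makes the conjugated maps equicontinuous. Part 4 of Theorem \ref{structure} is an analogue of Moss\'e's recognizability theorem for substitutions \cite{Mo}.

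\parag{Outline of this paper.}
The rest of this section collects the results that we quote. Section 2 describes the leaves of a connected Julia set. Section 3 proves the Structure Theorem (Theorem \ref{structure}), on blocks and holonomies. Section 4 proves the Main Theorem (Theorem \ref{main}) and the classification of quadratic maps (Corollary \ref{quadratic}).

\subsection{Preliminaries}

\parag{H\'enon maps.}
A \emph{H\'enon map} $f$ is a finite composition of maps $(x,y)\mapsto(p(x)-ay,x)$ of $\C^2$, where $a\ne0$ and $p$ is a polynomial of degree at least two. Its \emph{degree} is the product of the degrees of these polynomials. Let $K^+$ and $K^-$ be the closed sets of points with bounded forward and backward orbit. Set $J^\pm=\partial K^\pm$ and $J_f=J^+\cap J^-$. The set $K=K^+\cap K^-$ is compact. The map is \emph{hyperbolic} if $J_f$ is a hyperbolic set. The inverse of $f$ is conjugate to a H\'enon map, so we always assume $|\det Df|\le1$.

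\parag{Solenoids.}
The solenoid $\Sigma_d$ is the inverse limit of $\R/\Z$ under multiplication by $d\ge2$. It is a compact divisible group with character group $\Z[1/d]$. The shift $\sigma$ is multiplication by $d$, and its unstable leaves are the cosets of a dense subgroup $\R\subset\Sigma_d$. The spaces $\Sigma_d$ and $\Sigma_e$ are homeomorphic if and only if $d$ and $e$ have the same prime divisors \cite{Mc}.

\begin{theorem}[Bedford--Smillie \cite{BS1,BS6,BS7}]\label{BS}
Let $f$ be a hyperbolic H\'enon map of degree $d$ with connected $J_f$.
\begin{enumerate}
\item The set $J_f$ has local product structure. The unstable manifold $W^u(x)$ of each $x\in J_f$ is a copy of $\C$ contained in $J^-$.
\item The set $J^-\setminus K^+$ is a finite cover of $\Sigma_d\times(1,\infty)$. In particular it is locally the product of a Cantor set and a disk.
\item There is a continuous finite-to-one surjection $\omega:\Sigma_d\to J_f$ with $\omega\circ\sigma=f\circ\omega$.
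\end{enumerate}
\end{theorem}

By part 3, $f|J_f$ is topologically mixing and has entropy $\log d$.

\parag{Kneading sequences.}
Let $p$ be a hyperbolic quadratic polynomial with connected Julia set $J_p$. Up to conjugacy on $J_p$, we may take $p(z)=z^2+c$ with $0$ periodic, of period $n$ say. The \emph{kneading sequence} is the word $\nu_1\dots\nu_{n-1}$, where $\nu_i=1$ if $p^i(0)$ and $p(0)$ lie on the same side of $0$ in the Hubbard tree, and $\nu_i=0$ otherwise. Two such polynomials with the same kneading sequence are topologically conjugate on their Julia sets \cite{BN,Ne}. For the basic topology of $J_p$ see \cite{DH}.

\parag{Triods and $\theta$-curves.}
A \emph{triod} is a union of three arcs, its legs, which meet only at a common endpoint, its center. A \emph{$\theta$-curve} is a union of three arcs which meet only at their two common endpoints. In a locally connected continuum without $\theta$-curves, every point has arbitrarily small neighborhoods with finite boundary \cite[\S52.IV]{Ku}. The same then holds in a locally compact, locally connected metric space without $\theta$-curves, since each of its points has a neighborhood that is a locally connected continuum. Such a space is also locally arcwise connected.

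\section{Inverse limits and leaves}

\subsection{Smale spaces and holonomies}

\parag{Smale spaces.}
By a \emph{Smale space} $(X,\varphi)$ we mean an expansive, topologically mixing homeomorphism of an infinite compact metric space, with local product structure \cite[Ch.~7]{Ru}. By \cite{Fa,Ar} we can choose the metric and a number $\lambda>1$ so that
$$
\max\{\dist(\varphi x,\varphi y),\dist(\varphi^{-1}x,\varphi^{-1}y)\}=\lambda\dist(x,y)
\quad\text{if }\dist(x,y)\le1 .
$$
Suppose that the distance between two backward orbits never exceeds $1$. Then it is divided by $\lambda$ at every backward step, because one step multiplying it by $\lambda$ could be followed only by such steps. Hence
$$
\rho_u(x,y):=\lim_{n\to\infty}\lambda^n\dist(\varphi^{-n}x,\varphi^{-n}y)
$$
is a metric on each unstable set. We call these sets \emph{leaves}, give them the topology of $\rho_u$, and write $B(x,r)$ for their open balls. Reversing time gives a metric $\rho_s$ on each stable set. The following properties are standard.

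\begin{enumerate}
\item[(S1)] The map $\varphi$ multiplies $\rho_u$ by $\lambda$ and divides $\rho_s$ by $\lambda$. Each of them equals $\dist$ wherever it is at most $1$. If $\rho_u(x,y)\le1$ and $\rho_s(x,y)\le1$, then $x=y$. Closed balls in leaves are compact.
\item[(S2)] There is $\delta_0\in(0,1/2)$ such that, if $\dist(x,y)\le\delta_0$, exactly one point $[x,y]$ satisfies $\rho_s(x,[x,y])\le1/2$ and $\rho_u([x,y],y)\le1/2$. It depends continuously on $(x,y)$.
\item[(S3)] Every stable set meets every non-empty open subset of every leaf.
\item[(S4)] The leaves carry locally finite measures $\mu$, positive on open sets, which are preserved by the maps $v\mapsto[v,y]$ and multiplied by $e^{h_{\rm top}(\varphi)}>1$ under $\varphi$ \cite{RS}.
\end{enumerate}

Define $Q>0$ by $\lambda^Q=e^{h_{\rm top}(\varphi)}$. By (S4) and compactness, balls of a fixed small radius have measure bounded above and below. Applying powers of $\varphi$, we get
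\begin{equation}\label{regular}
C^{-1}r^Q\le\mu(B(x,r))\le Cr^Q\qquad(x\in X,\ r>0).
\end{equation}
Replacing $\dist$ by $\dist^\alpha$, where $0<\alpha\le1$, replaces $Q$ by $Q/\alpha$. So we may give any two Smale spaces the same exponent $Q$.

\parag{Example: Natural extensions.}
For a hyperbolic polynomial $p$, let $\hat J_p$ be the space of backward orbits in $J_p$, with shift $\hat p$. It is a Smale space, locally the product of an open subset of $J_p$ and a Cantor set. If $a\neq0$ is small, then $f(x,y)=(p(x)-ay,x)$ is hyperbolic and $f|J_f$ is conjugate to $\hat p$ \cite{HO,FS}; see also \cite{RT}.

\parag{Holonomies.}
A \emph{holonomy} is a continuous map $\gamma$ from an open subset of a leaf into a leaf, such that $\gamma(v)$ is in the stable set of $v$ and the \emph{displacement} $\sup_v\rho_s(v,\gamma v)$ is finite. Compositions of holonomies are holonomies, and so are their conjugates by powers of $\varphi$.

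\begin{lemma}\label{holonomy}
{\rm(a)} A holonomy is a local homeomorphism which locally preserves $\mu$.

{\rm(b)} Two holonomies on a connected open set which agree at one point are equal.

{\rm(c)} If $x$ and $y$ lie in one stable set, then an injective holonomy defined near $x$ sends $x$ to $y$.
\end{lemma}

\parag{Proof.}
After conjugating by a high power of $\varphi$, we may assume that the displacements in (a) and (b), and $\rho_s(x,y)$ in (c), are less than $\delta_0/2$. Then (S2) gives $\gamma(v)=[v,\gamma v_0]$ for $v$ near $v_0$. This map has the local inverse $w\mapsto[w,v_0]$, which proves (a). The formula also shows that the set where two holonomies agree is open as well as closed. For (c), take $v\mapsto[v,y]$. \QED

\subsection{Leaves of connected Julia sets}

We say that a Smale space is of \emph{cactus type} if its local stable sets are totally disconnected, and its leaves are locally connected and contain no $\theta$-curve.

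\begin{lemma}\label{plaque}
In a space of cactus type, every connected set of diameter at most $\delta_0$ lies in one leaf, and $\rho_u=\dist$ on it.
\end{lemma}

\parag{Proof.}
Fix $x$ in the set. The continuous map $v\mapsto[x,v]$ takes values in the local stable set of $x$, so it is constantly $x$. Thus $\rho_u(x,v)\le1/2$. \QED

In particular, such a space contains a triod if and only if some leaf does. We then call it \emph{branched}. In that case every non-empty open subset of every leaf contains a triod, by (S3) and Lemma \ref{holonomy}(c).

\begin{proposition}\label{cactus}
If $f$ is a hyperbolic H\'enon map with connected Julia set, then $(J_f,f)$ is of cactus type.
\end{proposition}

\parag{Proof.}
The leaf of $x$ is $J_f\cap W^u(x)$, with the topology induced from $W^u(x)\cong\C$. No neighborhood of $x$ in $W^u(x)$ is contained in $K^+$. Otherwise its iterates would stay in the compact set $K$, and the Cauchy estimates would contradict the expansion at $x$.

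\emph{No $\theta$-curves.} By the maximum principle, a Jordan curve in $J_f\cap W^u(x)$ bounds a disk of $W^u(x)$ contained in $K^+$. One of the three open arcs of a planar $\theta$-curve lies inside the Jordan curve formed by the other two. Its points would contradict the previous paragraph.

\emph{Stable sets.} Suppose that a local stable set contains a non-degenerate continuum $E$. The local unstable manifolds through $E$ give an embedding of $E\times D$ into $J^-$, where $D$ is an open disk. Some point of the image is outside $K^+$. Near that point we find a non-degenerate subcontinuum $E'$ and a disk $D'$ such that $E'\times D'$ embeds in the product of a Cantor set and a disk, by Theorem \ref{BS}(2). Being connected, $E'\times D'$ then embeds in the plane. This contradicts invariance of domain.

\emph{Local connectivity.} Let $L$ be the leaf of the fixed point $y=\omega(0)$. Some iterate $\sigma^k$ fixes every point $s_1,\dots,s_r$ of $\omega^{-1}(y)$. If $\omega(s)\in L$, then $\sigma^{-kn}s$ accumulates only at these fixed points, and so converges to one of them. Therefore $L=\bigcup_i\omega(s_i+\R)$.

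Each map $t\mapsto\omega(s_i+t)$ is continuous into $L$. It takes the value $y$ only at $t=0$, since $s_i$ is the only fixed point of $\sigma^k$ on its leaf. Replacing $t$ by $d^kt$ multiplies $\rho_u(y,\omega(s_i+t))$ by $\lambda^k$, so the map is proper. Thus $L$ is a quotient of a finite union of lines, and is locally connected. Every other leaf is locally homeomorphic to $L$, by (S3) and Lemma \ref{holonomy}(c). \QED

\section{Structure Theorem}

\parag{Blocks.}
A \emph{block} is a bounded connected open subset of a leaf which has finitely many boundary points in that leaf.

\begin{theorem}[Structure Theorem]\label{structure}
Let $(X,\varphi)$ be of cactus type. There are constants $b\ge1$, $\kappa\in(0,1)$ and $M\ge1$ with the following properties.
\begin{enumerate}
\item For all $x\in X$ and $r>0$ there is a block $A$ with at most $b$ boundary points such that $B(x,\kappa r)\subset A\subset B(x,r)$.
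\item For every $k\ge1$ there is $C_k$ such that each block $A$ with at most $k$ boundary points satisfies $(\diam A)^Q\le C_k\,\mu(A)$.
\item Every injective holonomy $\gamma$ defined on a ball $B(w,R)$ is $M$-bi-Lipschitz on $B(w,\kappa R/8)$.
\item If $X$ is branched, then every such $\gamma$ also satisfies $\rho_s(w,\gamma w)\le M/R$.
\end{enumerate}
\end{theorem}

We write $A(x,r)$ for a block as in part 1. Part 4 says that a large piece of a leaf determines its own transverse position. It fails in a solenoid, where transverse translations are injective holonomies on whole leaves.

\subsection{Proof of the Structure Theorem}

We first isolate the role of branching.

\begin{lemma}\label{pin}
Let $T$ be a triod with center $z$ in a leaf $L$ of a space of cactus type. Every embedding $\iota:T\to L$ sufficiently close to the inclusion fixes $z$.
\end{lemma}

\parag{Proof.}
Let $T_1,T_2,T_3$ be the legs. We claim that $z$ has an open neighborhood $N$ such that no path in $N\setminus\{z\}$ joins two different legs. Otherwise two legs $T_i,T_j$ are joined, away from $z$, by arcs arbitrarily close to $z$. We may take these arcs to meet $T_i\cup T_j$ only at their endpoints. One of them forms a Jordan curve through $z$ with a subarc of $T_i\cup T_j$. A second one, much closer to $z$, completes a $\theta$-curve. This proves the claim.

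Shorten the legs so that $T\subset N$. If $\iota$ is close to the inclusion, then $\iota(T)\subset N$, and the free end of each leg is joined to its image by a path in $N\setminus\{z\}$. By the claim, $\iota(T_i\cup T_j)$ contains $z$ whenever $i\ne j$. The only point common to these three arcs is $\iota(z)$. \QED

\parag{Proof of 1.}
Each $x_0$ lies in an arbitrarily small block $V$: take a component of a small open neighborhood with finite boundary. For $x$ near $x_0$ in $X$, the map $v\mapsto[v,x]$ carries $V$ to a block in $B(x,1)$ with the same number of boundary points. This block contains a ball about $x$ whose radius does not depend on $x$. Indeed, if $w$ is close to $x$ in its leaf, then $[w,x_0]\in V$ and $w=[[w,x_0],x]$. Compactness gives the statement for $r=1$. Powers of $\varphi$ give it for all $r$.

\parag{Proof of 2.}
Fix $a\in A$ and put $R=\diam A/3$. Since $A$ is connected, it contains points $a_0,\dots,a_k$ with $\rho_u(a,a_i)=iR/k$. The $k+1$ blocks $A(a_i,R/2k)$ are disjoint, so one of them contains no boundary point of $A$. It is connected and meets $A$, hence it lies in $A$. By (\ref{regular}), $\mu(A)\ge C^{-1}(\kappa R/2k)^Q$.

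\parag{Proof of 3.}
Let $v\ne v'$ be in $B(w,\kappa R/8)$. Put $r=\rho_u(v,v')$ and $r'=\rho_u(\gamma v,\gamma v')$. The block $A(v,2r/\kappa)$ contains $v'$, and its closure lies in $B(w,R)$. By Lemma \ref{holonomy}(a), its image is a block of the same measure with at most $b$ boundary points. So part 2 and (\ref{regular}) give $r'\le Mr$, for a suitable $M$.

For the opposite inequality, let $A=A(v,r)$ and $A'=A(\gamma v,2r'/\kappa)$. Then $v'\notin A$ and $\gamma v'\in A'$. Let $A''$ be the component of $A\cap\gamma^{-1}(A')$ containing $v$. Since $\gamma$ is injective, $A''$ has at most $2b$ boundary points and $\mu(A'')\le\mu(A')$. Hence $\diam A''\le M'r'$ for a constant $M'$.

Suppose that $M'r'<\kappa r$. Then $\overline{A''}\subset A$, so $\gamma(\partial A'')\subset\partial A'$. Thus $\gamma(A'')$ is open and closed in $A'$, and therefore equal to $A'$. Injectivity gives $v'\in A''\subset A$, which is false. Hence $r'\ge\kappa r/M'$.

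\parag{Proof of 4.}
By (S1) it suffices to treat $R=1$. Suppose that $\gamma_i$ are injective holonomies on $B(w_i,1)$ with $\rho_s(w_i,\gamma_iw_i)\to\infty$. We may assume that $w_i\to w$ and $\gamma_iw_i\to w'$ in $X$. Let $V$ be a small block containing $w$. By part 3, for all large $i$ the formula
$$
\tilde\gamma_i(v):=\bigl[\gamma_i([v,w_i]),\,w'\bigr]
$$
defines an injective holonomy from $V$ into $B(w',1/2)$. The two bracket maps in it move points by amounts that tend to zero uniformly. So part 3 gives
$$
M^{-1}\rho_u(v,v')-o(1)\le\rho_u(\tilde\gamma_iv,\tilde\gamma_iv')\le M\rho_u(v,v')+o(1),
$$
uniformly on $V$.

Choose a triod $T\subset V$, with center $z$. Along a subsequence, $\tilde\gamma_i|T$ converges uniformly to an embedding $\tilde\gamma$. Apply Lemma \ref{pin} to the triod $\tilde\gamma(T)$ and the embeddings $\tilde\gamma_i\circ\tilde\gamma^{-1}$. It gives $\tilde\gamma_i(z)=\tilde\gamma(z)$ for large $i$. By Lemma \ref{holonomy}(b), these $\tilde\gamma_i$ are one and the same holonomy. Let $\Delta$ be its displacement.

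For large $i$, the point $v_i=[w_i,w]$ lies in $V$, and $[v_i,w_i]=w_i$. Hence
$$
\rho_s(w_i,\gamma_iw_i)\le\rho_s(w_i,v_i)+\rho_s(v_i,\tilde\gamma_iv_i)+\rho_s(\tilde\gamma_iv_i,\gamma_iw_i)\le\Delta+1,
$$
a contradiction. \QED

\section{Rigidity}

\begin{theorem}[Main Theorem]\label{main}
Let $f$ and $g$ be hyperbolic H\'enon maps with connected Julia sets, of degrees $d$ and $e$.
\begin{enumerate}
\item Suppose that $J_f$ contains a triod. Then for every homeomorphism $h:J_f\to J_g$ there are integers $k,l\ge1$ and a homeomorphism $H:J_f\to J_g$ such that
$$
H\circ f^k=g^l\circ H\qquad\text{and}\qquad\sup_x\rho_u(hx,Hx)<\infty .
$$
In particular $d^k=e^l$.
\item If $J_f$ contains no triod, then $f|J_f$ is conjugate to the shift on $\Sigma_d$.
\end{enumerate}
Consequently, $J_f$ and $J_g$ are homeomorphic if and only if either $f|J_f$ and $g|J_g$ have conjugate positive iterates, or both sets are solenoids and $d$ and $e$ have the same prime divisors.
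\end{theorem}

For quadratic maps near one-dimensional ones, the iterates can be removed.

\begin{corollary}\label{quadratic}
Let $p$ and $q$ be hyperbolic quadratic polynomials with connected Julia sets. Let $f=(p(x)-ay,x)$ and $g=(q(x)-a'y,x)$, with $a,a'\ne0$ sufficiently small. The following are equivalent:
\begin{enumerate}
\item $J_f$ and $J_g$ are homeomorphic;
\item $p$ and $q$ have the same kneading sequence;
\item $f|J_f$ and $g|J_g$ are topologically conjugate.
\end{enumerate}
\end{corollary}

For instance, the rabbit and the airplane, with kneading sequences $11$ and $10$, give different spaces. The rabbits with rotation numbers $1/5$ and $2/5$ give the same space, although their ray portraits differ. So this classification is coarser than the one for oriented regular parts in \cite{Ca}.

\subsection{Homeomorphisms along and across the leaves}

In this subsection $(X,\varphi)$ and $(Y,\psi)$ are branched Smale spaces of cactus type, and $h:X\to Y$ is a homeomorphism. We choose metrics with the same exponent $Q$, and denote the expansion factors by $\lambda_X$ and $\lambda_Y$. Constants may depend on $h$.

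\begin{lemma}\label{along}
The map $h$ sends leaves onto leaves and is uniformly continuous for $\rho_u$. There is $M_1$ such that
$$
\rho_u(hx,hy)\le M_1(\rho_u(x,y)+1)
$$
whenever $x$ and $y$ lie in one leaf. The same holds for $h^{-1}$.
\end{lemma}

\parag{Proof.}
Two points at small $\rho_u$-distance lie in a small block. Its image is a connected set of small diameter, to which Lemma \ref{plaque} applies. This gives uniform continuity. Leaves are connected by Theorem \ref{structure}(1), so $h$ maps leaves into leaves. The same is true of $h^{-1}$, so $h$ is a homeomorphism between leaves and sends blocks to blocks.

Choose $\delta>0$ so that $h$ maps balls of radius $\delta$ into balls of radius $1$. Put $r=\rho_u(x,y)+1$ and $A=A(x,r/\kappa)$, so that $y\in A$. By (\ref{regular}), $A$ is covered by $O(r^Q)$ balls of radius $\delta$. Hence $\mu(hA)=O(r^Q)$. The block $hA$ has as many boundary points as $A$. Theorem \ref{structure}(2) now gives $\diam hA=O(r)$. \QED

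\begin{lemma}\label{across}
There are $t_0>0$ and $M_2$ such that, if $t=\rho_s(x,y)\le t_0$, then
$$
\rho_s(hx,[hx,hy])\le M_2\,t .
$$
\end{lemma}

\parag{Proof.}
Assume $t>0$, and put $\delta=\delta_0/2$. Let $n$ be the largest integer with $\lambda_X^nt\le\delta$, and let $R=\delta\lambda_X^n$. Then $R$ is comparable to $1/t$. The formula
$$
\gamma(v)=\varphi^n[\varphi^{-n}v,\varphi^{-n}y]
$$
defines an injective holonomy on $B(x,R)$. It sends $x$ to $y$, and its displacement is $O(t)$. By Lemma \ref{along}, if $t$ is small then $h(B(x,\kappa R/8))$ contains a ball $U=B(hx,R')$ with $R'$ comparable to $1/t$.

On $U$ consider $c=h\gamma h^{-1}$. As $t\to0$, $\dist(v,cv)\to0$ uniformly in $x$, $y$ and $v$. So for small $t$ we may define
$$
\hat c(v):=[v,cv]\qquad(v\in U),
$$
and $\rho_u(\hat cv,cv)\le\eta(t)$, where $\eta(t)\to0$. If $v'$ is near $v$, then $\rho_u(\hat cv,\hat cv')\le2\eta(t)+\rho_u(cv,cv')\le1$. By (S1) and (S2), $\hat c$ is therefore continuous for $\rho_u$, and so it is a holonomy.

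We check that $\hat c$ is injective. If $\hat cv=\hat cv'$, then $\rho_s(v,v')\le1$ and $\rho_u(cv,cv')\le2\eta(t)$. By Lemma \ref{along} and Theorem \ref{structure}(3), the map $c^{-1}$ has a modulus of continuity on $c(U)$ which does not depend on $x$ and $y$. So $\rho_u(v,v')\le1$ when $t$ is small, and (S1) gives $v=v'$.

Since $\hat c(hx)=[hx,hy]$, the lemma follows from Theorem \ref{structure}(4). \QED

The next lemma corresponds to the step in \cite{CK} which shows that the translation of the solenoid at infinity is trivial.

\begin{lemma}\label{translation}
There is $\varepsilon>0$ such that every homeomorphism $G$ of $Y$ with $\sup_v\dist(Gv,v)\le\varepsilon$ satisfies $\rho_u(Gv,v)\le1/2$ for all $v$.
\end{lemma}

\parag{Proof.}
By Lemma \ref{along}, $G$ maps leaves continuously to leaves. As in the previous proof, $\hat G(v):=[v,Gv]$ is a holonomy on each leaf if $\varepsilon$ is small.

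Suppose that $v,v'$ lie in one leaf and $\hat Gv=\hat Gv'$. Then $\rho_s(v,v')\le1$, and $Gv$ and $Gv'$ lie in a block whose diameter tends to zero with $\varepsilon$. The preimage of this block under $G$ is connected, and its diameter is larger by at most $2\varepsilon$. For small $\varepsilon$, Lemma \ref{plaque} gives $\rho_u(v,v')\le1$, so $v=v'$.

Thus $\hat G$ is injective on whole leaves. Letting $R\to\infty$ in Theorem \ref{structure}(4), we get $[v,Gv]=v$. \QED

\begin{theorem}\label{abstract}
There are integers $k,l\ge1$ and a homeomorphism $H:X\to Y$ such that $H\varphi^k=\psi^lH$ and $\sup_x\rho_u(hx,Hx)<\infty$.
\end{theorem}

\parag{Proof.}
For $n\ge0$, choose $m=m(n)$ with $\lambda_X^n\le\lambda_Y^m<\lambda_Y\lambda_X^n$, and set
$$
h_n:=\psi^{-m(n)}\circ h\circ\varphi^n .
$$
We claim that this family is equicontinuous. Let $x,y$ be close, and put $z=[x,y]$, $t=\rho_s(x,z)$ and $r=\rho_u(z,y)$. Lemma \ref{along} gives
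$$
\rho_u(h_nz,h_ny)\le M_1r+M_1\lambda_Y^{-m}.
$$
Apply Lemma \ref{across} to $\varphi^nx$ and $\varphi^nz$. It shows that $w=\psi^{-m}[h\varphi^nx,h\varphi^nz]$ satisfies
$$
\rho_s(h_nx,w)\le M_2\lambda_Yt,\qquad\rho_u(w,h_nz)\le\lambda_Y^{-m}.
$$
So $\dist(h_nx,h_ny)$ is uniformly small when $\dist(x,y)$ is small and $n$ is large. Each of the finitely many remaining $h_n$ is uniformly continuous. This proves the claim.

By the Arzel\`a--Ascoli theorem there are $n<n'$, with $m(n)<m(n')$, such that $h_n$ and $h_{n'}$ are uniformly $\varepsilon$-close. Lemma \ref{translation}, applied to $h_{n'}h_n^{-1}$, gives $\rho_u(h_{n'}x,h_nx)\le1/2$ for all $x$. Put $k=n'-n$ and $l=m(n')-m(n)$, and define
$$
H_j:=\psi^{-jl}\circ h\circ\varphi^{jk}\qquad(j\ge0).
$$
We have $h_n=\psi^{-m(n)}H_0\varphi^n$ and $h_{n'}=\psi^{-m(n)}H_1\varphi^n$. Hence $\rho_u(H_1x,H_0x)$ is bounded. By Lemma \ref{along}, so is $\rho_u(H_1^{-1}y,H_0^{-1}y)$. Now (S1) gives, uniformly in $x$ and $y$,
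$$
\rho_u(H_{j+1}x,H_jx)=O(\lambda_Y^{-jl}),\qquad
\rho_u(H_{j+1}^{-1}y,H_j^{-1}y)=O(\lambda_X^{-jk}).
$$
Thus $H_j$ and $H_j^{-1}$ both converge uniformly. The limit $H$ of $H_j$ is a homeomorphism at bounded $\rho_u$-distance from $H_0=h$, and $\psi^{-l}H\varphi^k=H$. \QED

\subsection{Julia sets without triods}

\begin{proposition}\label{solenoid}
Let $f$ be a hyperbolic H\'enon map of degree $d$ whose Julia set is connected and contains no triod. Then $f|J_f$ is conjugate to the shift on $\Sigma_d$.
\end{proposition}

\parag{Proof.}
Each leaf is connected, locally connected, locally compact and non-compact, and contains no triod. So it is a line or a half-line. We use $\mu$ as arclength, which makes each leaf isometric to an interval of $\R$.

For $s\in\Sigma_d$ and $t\in\R$, let $\ell(s,t)$ be the length of the arc between $\omega(s)$ and $\omega(s+t)$. The entropy is $\log d$, so (S4) gives
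$$
\ell(d\cdot s,\,d\cdot t)=d\cdot\ell(s,t).
$$
The function $\ell$ is continuous for small $|t|$, since $\mu$ has no atoms and is preserved by holonomies. By scaling, it is continuous everywhere and satisfies $\ell(s,t)\le C|t|$.

Thus $\omega$ is Lipschitz along each leaf. It is not constant there, so its derivative along the leaf exists at some point $s_0$ and has absolute value $\alpha>0$. Let $s_\infty$ be an accumulation point of $d^ns_0$. Along a subsequence,
$$
\ell(s_\infty+t,t')=\lim d^n\,\ell(s_0+d^{-n}t,\,d^{-n}t')=\alpha|t'|
$$
for all $t,t'\in\R$. As $s_\infty+\R$ is dense, $\ell(s,t)=\alpha|t|$ for all $s$ and $t$. So $\omega$ maps each leaf of $\Sigma_d$ onto a leaf of $J_f$ by a similarity of ratio $\alpha$.

Suppose that $\omega(s)=\omega(s')$. Then $\omega(s+t)=\omega(s'\pm t)$, with a fixed sign, for all $t\in\R$. By density this holds for all $t\in\Sigma_d$. If the sign is minus, choose $t_1\in\Sigma_d$ with $2t_1=s'-s$, and put $v=s+t_1$. Then $\omega(v+t)=\omega(v-t)$, although $\omega$ is injective on leaves. So the sign is plus.

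The fibers of $\omega$ are therefore the cosets of a finite subgroup $F$, and $f|J_f$ is conjugate to multiplication by $d$ on $\Sigma_d/F$. The character group of $\Sigma_d/F$ has finite index in $\Z[1/d]$, so it is of the form $N\Z[1/d]$. Hence $\Sigma_d/F$ and $\Sigma_d$ are isomorphic topological groups. \QED

\parag{Proof of the Main Theorem.}
By Proposition \ref{cactus}, both Julia sets are of cactus type. If they are homeomorphic and $J_f$ contains a triod, then both are branched. Theorem \ref{abstract} gives $H$, and comparing entropies gives $d^k=e^l$. Part 2 is Proposition \ref{solenoid}. The last assertion follows from these two parts and the classification of solenoids. \QED

\subsection{Combinatorics of quadratic maps}

\parag{Proof of Corollary \ref{quadratic}.}
We identify $J_f$ and $J_g$ with $\hat J_p$ and $\hat J_q$, and assume that $0$ is periodic under $p$ and $q$. The implications $2\Rightarrow3\Rightarrow1$ follow from the facts quoted in Sections 1 and 2. Assume 1.

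If $0$ is fixed by $p$, then $J_p$ is a Jordan curve. Otherwise $J_p$ is a locally connected continuum which properly contains a Jordan curve, so it contains a triod. Thus either both periods are $1$ and we are done, or both spaces are branched. In the second case the Main Theorem gives a homeomorphism $H$ with $H\hat p^k=\hat q^kH$.

For $i\in\Z$, let $\pi_i(x)\in J_p$ be the zeroth coordinate of $\hat p^{-i}x$, so that $\pi_i=p\circ\pi_{i+1}$. Define $\pi'_i$ in the same way for $q$.

\emph{Step 1: $H$ respects the projections.}
If $i$ is large and $\pi_ix=\pi_iy$, then the forward orbits of $x$ and $y$ stay very close. So do the $q^k$-orbits of $\pi'_0Hx$ and $\pi'_0Hy$. These two points are then equal, since $q$ is expanding on $J_q$. Thus $\pi'_0H$ factors through $\pi_i$. The same argument applies to $H^{-1}$, and both indices can be shifted by any multiple of $k$.

So for each $i$ there are indices $j>j'$ and $i'<i$, and continuous maps $A,B,A'$, with
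$$
\pi_iH^{-1}=A\pi'_j,\qquad\pi'_{j'}H=B\pi_i,\qquad\pi_{i'}H^{-1}=A'\pi'_{j'} .
$$
Then $BA=q^N$, where $N=j-j'$, and $A'B=p^{i-i'}$. In particular $B$ is locally injective.

The level sets of $A$ partition each fiber of the covering $q^N:J_q\to J_q$. Take two lifts of one path under this covering. The set of times at which $A$ agrees on them is closed, and it is open because $B$ is locally injective. So the partitions are invariant under monodromy.

Let $\zeta:\R/\Z\to J_q$ be the landing map of external rays. The lifts of the loop $\zeta$ are the paths $t\mapsto\zeta((t+r)/2^N)$ for $0\le r<2^N$. Its monodromy is therefore a single cycle of length $2^N$. Such a cycle has exactly $N+1$ invariant partitions, and these are given by the level sets of $q^0,q^1,\dots,q^N$. As $J_q$ is path connected, $A$ has the same level sets as one of these iterates.

Consequently, $H$ carries the partition into fibers of $\pi_i$ to the partition into fibers of some $\pi'_{j(i)}$. The map $i\mapsto j(i)$ is strictly increasing. It is onto, by the same argument for $H^{-1}$, so it is a translation. After composing $H$ with a power of $\hat q$, we may assume $j(i)=i$. We obtain homeomorphisms $\chi_i:J_p\to J_q$ with $\chi_i\pi_i=\pi'_iH$, and hence
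$$
\chi_i\circ p=q\circ\chi_{i+1}\qquad(i\in\Z).
$$

\emph{Step 2: The kneading sequences agree.}
The Jordan curves in $J_p$ are the boundaries of the bounded Fatou components. Let $\Gamma_r$ be the one that surrounds $p^r(0)$, and define $\Gamma'_r$ likewise for $q$. The curve $\Gamma_0$ is the only Jordan curve in $J_p$ on which $p$ is not injective. So $\chi_i(\Gamma_0)=\Gamma'_0$ for all $i$. By induction on $r$, $\chi_i(\Gamma_r)=\Gamma'_r$ for all $i$ and $r$. In particular the two critical points have the same period $n$.

For $0<r<n$, all paths in $J_p$ from $\Gamma_r$ to $\Gamma_0$ first meet $\Gamma_0$ at one point $z_r$. This is the point where the arc of the Hubbard tree from $0$ to $p^r(0)$ leaves the critical Fatou component. Thus $\nu_r=1$ if and only if $z_r=z_1$. This condition is preserved by $\chi_0$, so $p$ and $q$ have the same kneading sequence. \QED

\begin{thebibliography}{99}
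\small
\bibitem{ABC} A. Anu\v si\'c, H. Bruin, J. \v Cin\v c, \emph{The core Ingram conjecture for non-recurrent critical points}, arXiv:1512.07073.
\bibitem{Ar} A. Artigue, \emph{Self-similar hyperbolicity}, Ergodic Theory Dynam. Systems 38 (2018).
\bibitem{BBS} M. Barge, H. Bruin, S. \v Stimac, \emph{The Ingram conjecture}, Geom. Topol. 16 (2012).
\bibitem{BSw} M. Barge, R. Swanson, \emph{Rigidity in one-dimensional tiling spaces}, Topology Appl. 154 (2007).
\bibitem{BN} L. Bartholdi, V. Nekrashevych, \emph{Iterated monodromy groups of quadratic polynomials, I}, Groups Geom. Dyn. 2 (2008).
\bibitem{BS1} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991).
\bibitem{BS6} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VI: Connectivity of $J$}, Ann. of Math. 148 (1998).
\bibitem{BS7} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. VII: Hyperbolicity and external rays}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
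\bibitem{Ca} C. Cabrera, \emph{On the classification of laminations associated to quadratic polynomials}, J. Geom. Anal. 18 (2008).
\bibitem{CK} C. Cabrera, T. Kawahira, \emph{Topology of the regular part for infinitely renormalizable quadratic polynomials}, arXiv:0706.4225.
\bibitem{DH} A. Douady, J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. Orsay, 1984--85.
\bibitem{Fa} A. Fathi, \emph{Expansiveness, hyperbolicity and Hausdorff dimension}, Comm. Math. Phys. 126 (1989).
\bibitem{FS} J. E. Forn\ae ss, N. Sibony, \emph{Complex H\'enon mappings in $\C^2$ and Fatou--Bieberbach domains}, Duke Math. J. 65 (1992).
\bibitem{HO} J. H. Hubbard, R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain II: projective and inductive limits of polynomials}, in Real and Complex Dynamical Systems, Kluwer, 1995.
\bibitem{Ku} K. Kuratowski, \emph{Topology}, Vol. II, Academic Press, 1968.
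\bibitem{Kw} J. Kwapisz, \emph{Rigidity and mapping class group for abstract tiling spaces}, Ergodic Theory Dynam. Systems 31 (2011).
\bibitem{Mc} M. C. McCord, \emph{Inverse limit sequences with covering maps}, Trans. Amer. Math. Soc. 114 (1965).
\bibitem{Mo} B. Moss\'e, \emph{Puissances de mots et reconnaissabilit\'e des points fixes d'une substitution}, Theoret. Comput. Sci. 99 (1992).
\bibitem{Ne} V. Nekrashevych, \emph{Self-similar groups}, Amer. Math. Soc., 2005.
\bibitem{RT} R. Radu, R. Tanase, \emph{A new proof of a theorem of Hubbard--Oberste-Vorth}, arXiv:1511.03256.
\bibitem{Ru} D. Ruelle, \emph{Thermodynamic formalism}, Addison-Wesley, 1978.
\bibitem{RS} D. Ruelle, D. Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology 14 (1975).
\end{thebibliography}

\end{document}
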